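\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\numberwithin{equation}{subsection}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\mathcal Hom}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\red}{\mathrm{red}}
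\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title[Characteristic cycles of motives]{A Riemann--Roch theorem for characteristic cycles of motives in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-projective scheme over a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field. We prove that every constructible motive on $X$ is holonomic: its singular support has dimension at most $\dim X$. We attach to such a motive a characteristic cycle. It can be computed from any $\ell$-adic realization, and its multiplicities lie in $\Z[1/p]$ and do not depend on $\ell$.

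The main result is that this cycle commutes with projective pushforward in Chow groups. This is an arithmetic form of Saito's pushforward conjecture. Pushing forward to the base gives a conductor formula with coefficients, and shows that Bloch's localized Chern class extends to a natural transformation on the Grothendieck groups of motives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $\OO_K$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$ and algebraically closed residue field $k$. Put $S=\Spec\OO_K$, with generic point $\eta$ and closed point $s$, and let $\ell\neq p$ be a prime. The Artin conductor of an $\ell$-adic complex $\G$ on $S$ is
$a(\G)=\operatorname{rank}\G_{\bar\eta}-\operatorname{rank}\G_s+\operatorname{Sw}\G_{\bar\eta}$.
For a regular flat projective scheme $f:Y\to S$ of dimension $y$, Bloch's formula \cite{Blo} reads
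\begin{equation}\label{eq:bloch}
-a(f_*\Q_\ell)=(-1)^y\deg\bigl(c^{Y}_{y,Y_s}(\Omega^1_{Y/S})\cap[Y]\bigr).
\end{equation}
Kato and Saito \cite{KS04} proved it when the reduced special fibre has normal crossings, and Beraldo and Pippi \cite{BP24,BP25} proved it in general.

Over a perfect field, the analogue of \eqref{eq:bloch} is one instance of a Riemann--Roch formula
\begin{equation}\label{eq:RR}
CC(f_*\F)=f_!\,CC(\F)
\end{equation}
for the characteristic cycles of \cite{Sai17}. Saito conjectured that \eqref{eq:RR} holds in a Chow group for every proper $f$. He proved it for projective morphisms under a dimension hypothesis \cite{Sai21}, and Abe \cite{Abe} proved it after inverting $p$. Bao, Xiong and Yang \cite{BXY} ask for Milnor and conductor formulas to be lifted from numbers to classes, and they use \eqref{eq:RR} to show that their geometric non-acyclicity class commutes with pushforward. It is natural to ask for the same in the arithmetic case.

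\begin{question}\label{q}
Is \eqref{eq:bloch} the pushforward to $S$ of an identity \eqref{eq:RR} between algebraic cycles in mixed characteristic?
\end{question}

\subsection{}
Saito \cite{Sai22} constructed a substitute $FT^*X$ for the cotangent bundle along the special fibre. Ooe and Takeuchi \cite{OT} recently proved that an \'etale sheaf has a singular support there, of dimension at most $\dim X$. Ooe \cite{Ooe} defined a characteristic cycle for rank one sheaves on arithmetic surfaces, using the conductor formula of \cite{KS13}. The constructions available over a field do not extend. The one in \cite{Sai17} needs many morphisms to curves, the one in \cite{Abe} needs Artin--Schreier sheaves, and the microlocal one of Saito, Xiong and Yang \cite{SXY} needs the absolute product $X\times X$.

We answer Question~\ref{q} for constructible motives with rational coefficients. They include the constructible \'etale sheaves of $\Q$-vector spaces with finite monodromy, so there is no restriction on wild ramification, and they are stable under the six operations. Let $X$ be smooth and quasi-projective over $S$, of pure dimension $n$. In Section~2 we define closed conical subsets $C$ of $T^*X$, their Chow groups $\CH_i(C)$, the operations $f_\circ$ and $f_!$, and an intersection product $(-,d\pi)$. An $n$-cycle has a horizontal part in $T^*X_\eta$ and a vertical part in $FT^*X$.

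\begin{theorem}[Holonomicity]\label{thm:hol}
For every constructible motive $\M$ on $X$, there is a smallest closed conical subset $SS(\M)$ of $T^*X$ on which $\M$ is micro-supported, and $\dim SS(\M)\leq n$.
\end{theorem}

A motive is \emph{pure} if it is a direct summand of a finite sum of objects $g_*\one(i)[2i]$, with $g:Y\to X$ projective and $Y$ regular. The classes of pure motives generate $K_0(\DM(X))$, by \cite{Bon,Heb}.

\begin{theorem}\label{thm:main}
There is a canonical homomorphism $CC$ from $K_0(\DM(X))$ to the group of $n$-cycles on $T^*X$ with coefficients in $\Z[1/p]$, with the following properties.
\begin{enumerate}
\item $($Realizations$)$ Let $\ell\neq p$, and let $\F$ be a $\Z_\ell$-complex such that $\F\otimes\Q$ is the realization $\M_\ell$ of $\M$. Then $CC(\M)$ is the cycle $CC(\F)$ of Definition~\ref{def:CC}. It is supported on $SS(\F)$ and commutes with \'etale pullback.
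\item $($Normalization$)$ The horizontal part of $CC(\M)$ is $-CC(\F|_{X_\eta})$, the latter being the usual characteristic cycle in characteristic zero. For a regular integral closed subscheme $W\subset X$, we have $CC(\one_W)=(-1)^{\dim W}[T^*_WX]$.
\item $($Pushforward$)$ Write $[\M]=\sum\pm[\M_j]$ with $\M_j$ pure, and put $C=\bigcup SS(\M_j)$; if $\M$ is pure we may take $C=SS(\M)$. Let $f:X\to X'$ be projective, with $X'$ smooth and quasi-projective over $S$ of pure dimension $n'$. Then
\begin{equation}\label{eq:main}
CC(f_*\M)=f_!\,CC(\M)\quad\text{in }\CH_{n'}(f_\circ C).
\end{equation}
If $\dim f_\circ SS(\F)\leq n'$, the two sides are equal as cycles.
\item $($Conductor formula$)$ If $f:X\to S$ is projective, then $-a(f_*\M_\ell)=\deg\,(CC(\M),d\pi)$.
\end{enumerate}
\end{theorem}

Formula \eqref{eq:main} carries no hypothesis on the dimension of $f_\circ C$. Intersecting it with $d\pi$ gives a statement about zero-cycles.

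\begin{corollary}\label{cor}
The homomorphisms $cc=(CC(-),d\pi):K_0(\DM(X))\to\CH_0(X_s)_\Q$ commute with projective pushforward. For $X=S$ we have $cc(\M)=-a(\M_\ell)$. For $g:Y\to X$ projective, with $Y$ regular and flat over $S$ of dimension $y$, we have
\begin{equation}
cc(g_*\one)=(-1)^y\,g_*\bigl(c^{Y}_{y,Y_s}(\Omega^1_{Y/S})\cap[Y]\bigr).
\end{equation}
\end{corollary}

So every linear relation among the motives $g_*\one$ implies the same relation, up to rational equivalence, among their signed Bloch classes. The case $X=S$ recovers \eqref{eq:bloch}; the proof does not use \cite{KS04,BP24,BP25}.

Two limitations should be stated. For a mixed motive, the set $C$ in \eqref{eq:main} has dimension at most $n$ but may be larger than $SS(\M)$. For an $\ell$-adic complex that does not come from a motive, we only obtain multiplicities in $\Z_\ell$ and the formula \eqref{eq:RR} in the homology of $f_\circ SS(\F)$.

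\subsection{}
The main idea is a replacement for $\F\boxtimes\F^\vee$ on the missing product $X\times X$. On an alteration $Y$ of $X$, the complex $\F^\vee$ becomes unipotent along a divisor with normal crossings. It then extends to a complex $U$ on a smooth $S$-scheme $M$ containing $Y$, and we work with $\F\boxtimes U$ on $X\times_SM$. The identity of $\F$ gives a class on the conormal bundle of $Y$, which we localize on the singular support. This follows the pattern of Kashiwara--Schapira \cite{KSch} and of \cite{SXY}, but in place of microlocalization we use, for a hypersurface, the cone that underlies the non-acyclicity classes of Yang and Zhao \cite{YZ}. Since this cone exists for motives, Theorem~\ref{thm:hol} shows that the class is algebraic.

The proof of Theorem~\ref{thm:hol} in Section~3 follows the Radon transform arguments of Beilinson \cite{Bei} and of \cite[\S3]{OT}. The additional step is Proposition~\ref{prop:generic}, which rests on a geometric result of \cite{OT}. The idea of a microlocal theory of motives is due to Cisinski; see the introduction of \cite{SXY}. Section~4 constructs the $\ell$-adic class, and Section~5 proves Theorem~\ref{thm:main}.

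\subsection*{Notation and Conventions}
\begin{enumerate}
\item Schemes are separated and of finite type over $S$. The dimension of a flat integral scheme is that of its generic fibre plus one. We put $d=n-1$.
\item $\DM(T)$ is the category of constructible Beilinson motives on $T$. We use its six operations and absolute purity \cite{CD19}, and its $\ell$-adic realization, which commutes with them \cite{CD16}. For $Z$ closed in a regular $T$, we have $H^{2c}_Z(T,\Q(c))=\CH_{\dim T-c}(Z)_\Q$. We write $H_{2i}(Z)$ for $\ell$-adic Borel--Moore homology.
\item $\Lambda$ denotes a ring $\Z/\ell^\nu$, and $\F^\vee=\HH(\F,\Lambda)$. We put $\tw i=(i)[2i]$. Functors are derived, and cones and fibres are taken in the stable $\infty$-categories.
\item We use Gabber's theorem \cite[Exp.~X, Theorems~2.1 and~2.4]{ILO}: an integral scheme has a regular projective alteration of degree prime to $\ell$, on which the inverse image of a given proper closed subset lies in a divisor with simple normal crossings.
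\end{enumerate}

\section{Cycles on the cotangent bundle}

\subsection{}\label{ss:cov}
By a \emph{point} of a scheme $T$ we mean an element of $T(k)$ or of $T(\bar K)$. For $T$ regular, let $T_t^*T$ be $\mathfrak m_t/\mathfrak m_t^2$ in the first case and the fibre of $\Omega^1_{T_\eta/K}$ in the second. The Frobenius--Witt differentials form a vector bundle $FT^*T$ on $T_s$, and the universal derivation $\omega$ maps $T^*_tT$ bijectively, and Frobenius-semilinearly, to its fibre at $t\in T(k)$ \cite{Sai22}. We use this to regard covectors as points of $FT^*T$. For our smooth scheme $X$ there is an exact sequence
\begin{equation}\label{eq:FW}
0\to\OO_{X_s}\cdot\omega(\pi)\to FT^*X\to F^*T^*X_s\to0 .
\end{equation}
Let $L/K$ be finite and let $\gamma\in X(\OO_L)$ have closed point $x$. In terms of cotangent complexes, put
\begin{equation}
\mathcal L_\gamma=H_1(\mathbb L_{\OO_L/X})=\ker(\gamma^*\Omega^1_{X/S}\to\Omega^1_{\OO_L/\OO_K}).
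\end{equation}
We call its elements \emph{integral covectors}. The \emph{reduction} of an integral covector is its image in $H_1(\mathbb L_{k/X})=T^*_xX$. Both notions are functorial in $L$ and $X$.

\begin{definition}\label{def:cone}
\begin{enumerate}
\item A \emph{closed conical subset} $C$ of $T^*X$ is a pair of closed conical subsets $C_\eta\subset T^*X_\eta$ and $C_s\subset FT^*X$, containing the zero sections, such that $C_s$ contains the reductions of the integral covectors in $C_\eta$. We put $\dim C=\max(\dim C_\eta+1,\dim C_s)$.
\item A \emph{cone over $X$} is a reduced closed conical subscheme $\K$ of a vector bundle on a projective $X$-scheme, together with homogeneous $X$-morphisms $\sigma:\K\to T^*(X/S)$ of degree $1$ and $\kappa:\K_{s,\red}\to FT^*X$ of degree $p$, such that:
\begin{enumerate}
\item $\kappa$ lifts the Frobenius twist of $\sigma$ in \eqref{eq:FW};
\item $\sigma|_{\K_\eta}$ and $\kappa$ vanish only on the zero section;
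\item for $v\in\K(\OO_L)$, the covector $\sigma(v)$ is integral, with reduction $\kappa(v(s))$.
\end{enumerate}
It is \emph{supported on $C$} if $\sigma(\K_\eta)\subset C_\eta$ and $\kappa(\K_s)\subset C_s$. Morphisms of cones are the proper homogeneous $X$-morphisms compatible with $\sigma$ and $\kappa$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:contract}
Let $\K$ be a cone, and let $\widehat\K$ be the relative spectrum over $X$ of the direct image of $\OO_\K$. Then $\widehat\K$ is of finite type, and $\rho:\K\to\widehat\K$ is proper and surjective. The fibres of $\rho$ are the connected components of the fibres of $\sigma|_{\K_\eta}$ and of $\kappa$. In particular, $\dim\widehat\K\leq\dim C$ if $\K$ is supported on $C$.
\end{lemma}
\begin{proof}
By the main theorem of \cite{Wit}, a line bundle on a proper scheme over an excellent base is relatively semiample if it is so in characteristic zero and on each fibre over a point of positive characteristic. Apply this to $\OO(1)$ on $\PP(\K)$ over $X$. By (b), it is relatively generated by sections over $X_\eta$, and $\OO(p)$ is generated by sections on the reduced fibres over $X_s$. In characteristic $p$, semiampleness is insensitive to nilpotents. So $\OO(1)$ is semiample over $X$.

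Hence there is a homogeneous morphism from $\K$ to an affine $X$-scheme of finite type which vanishes only on the zero section. It is proper, and $\rho$ is its Stein factorization. The morphisms $\sigma|_{\K_\eta}$ and $\kappa$ are also proper with affine target over $X$. Thus each of them contracts the same connected subschemes as $\rho$.
\end{proof}

\subsection{}\label{ss:chow}
Taking colimits over the cones supported on $C$, we define
\begin{equation}
\CH_i(C)=\varinjlim\CH_i(\widehat\K)_\Q,\qquad H_{2i}(C)=\varinjlim H_{2i}(\widehat\K,\Z_\ell).
\end{equation}
A class on a cone $\K$ gives an element of these groups through $\rho_*$. The morphism $\sigma$ factors through $\widehat\K$, and $\kappa$ does so up to a universal homeomorphism.

An \emph{$n$-cycle on $T^*X$} is a linear combination of integral conical subschemes of $T^*X_\eta$ of dimension $n-1$ (horizontal) and of $FT^*X$ of dimension $n$ (vertical). Suppose $\dim C\leq n$. Then $\CH_n(\widehat\K)_\Q$ and $H_{2n}(\widehat\K)$ are free on the $n$-dimensional components. Pushing the flat components forward by $\sigma$ and the others by $\kappa$ defines maps $\cyc$ from $\CH_n(C)$ and $H_{2n}(C)$ to the $n$-cycles with coefficients in $\Q$ and $\Z_\ell$.

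The first of these maps is injective, and we use it to regard $\CH_n(C)$ as a group of cycles. Indeed, any $n$-dimensional component of $\widehat\K$ is the image of an integral subcone of dimension $n$. If two such cones have the same image in $C$, they are dominated by a third, namely a component of the locus in their product over $X$ where the two covectors agree. So their classes are proportional.

Let $f:X\to X'$ be as in Theorem~\ref{thm:main}. Let $f_\circ C$ consist of the zero section and the covectors of $X'$ whose pullback to some point of $X$ lies in $C$. For a cone $\K$, the reduced fibre product of $\K$ and $f^*T^*(X'/S)$ over $T^*(X/S)$ is a cone over $X'$. To see this, use \eqref{eq:FW} to define $\kappa$, and note that a covector is integral if its pullback is. The Gysin pullback along $df:f^*T^*(X'/S)\to T^*(X/S)$ is compatible with $\rho_*$, since $\sigma$ factors through $\widehat\K$. It therefore induces
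\begin{equation}
f_!:\CH_n(C)\to\CH_{n'}(f_\circ C),\qquad f_!:H_{2n}(C)\to H_{2n'}(f_\circ C).
\end{equation}

Away from the zero section of $\K$, the locus $\sigma^{-1}(0)$ lies in the special fibre, and there $\kappa=\tau\cdot\omega(\pi)$ for an invertible function $\tau$ of degree $p$. For $\alpha\in\CH_n(C)$ we put
\begin{equation}
(\alpha,d\pi)=p^{-1}\,(\sigma^!\alpha)\cdot\{\tau=1\}\in\CH_0(X_s)_\Q .
\end{equation}
For the class of an $n$-dimensional cone, this is the image of the localized top Chern class of the section $\sigma$ of $\Omega^1_{X/S}\otimes\OO(1)$ on $\PP(\K)$. Functoriality of Gysin maps gives
\begin{equation}\label{eq:dpi}
(f_!\alpha,d\pi)=f_*(\alpha,d\pi).
\end{equation}

\subsection{}\label{ss:pairs}
A \emph{pair} over $X$ is a regular quasi-projective $X$-scheme $g:Y\to X$ of pure dimension, with a finite family $(D_j)$ of regular divisors crossing normally. A \emph{morphism} of pairs is an $X$-morphism $h:Y_1\to Y$ such that each $h^*D_j$ is either all of $Y_1$ or an integral combination of the divisors of $Y_1$.

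An \emph{embedding} of $Y$ is a closed immersion into a smooth quasi-projective $S$-scheme $M$, with divisors $E_j$ having simple normal crossings relative to $S$, such that $E_j|_Y=D_j$. To find one, embed $Y$ in an open subset of a product of projective spaces to which the $\OO(D_j)$ extend, and take the total space of their direct sum.

\begin{lemma}\label{lem:emb}
Let $h:Y_1\to Y$ be a morphism of pairs, with embeddings in $M_1$ and $M$. There is an embedding $Y_1\to M_2$, affine over $M\times_SM_1$, such that the morphism $M_2\to M$ extending $h$ has the following property.
\begin{enumerate}
\item[(T)] The inverse image of each $E_j$ is all of $M_2$ or a combination of the divisors of $M_2$. The inverse image of $Y$ is regular, has the same codimension as $Y$, and is made a pair by the divisors of $M_2$.
\end{enumerate}
The morphism $M_2\to M_1$ extending the identity of $Y_1$ also has property {\rm (T)}.
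\end{lemma}
\begin{proof}
Replacing $M$ by the intersection of the $E_j$ with $h^*D_j=Y_1$, we may assume $h^*D_j=\sum_ka_{jk}D_{1,k}$ for all $j$. Let $M_2$ be the scheme over $M\times_SM_1$ of isomorphisms $u_j:\OO(\sum_ka_{jk}E_{1,k})\to\OO(E_j)$ that respect the canonical sections, with the divisors pulled back from $M_1$. It receives $Y_1$.

In local equations $x_j$ and $y_k$ for the divisors, $M_2$ is defined by $x_j=u_j\prod_ky_k^{a_{jk}}$ with $u_j$ invertible. So it is smooth over $M_1$, which proves the last assertion. The inverse image of $Y$ is defined by the same equations in a torus bundle over $Y\times_SM_1$. At a given point, the $x_j$ and $y_k$ that vanish there are part of a regular system of parameters of this regular scheme. Each equation determines $x_j$ if $x_j$ vanishes, and $u_j$ otherwise. This proves (T).
\end{proof}

\subsection{}\label{ss:Xi}
Given an embedding of a pair $Y$, we view $Y$ as a closed subscheme of $N=X\times_SM$, with conormal bundle $N_Y^*$. Let $\Xi_Y\subset N^*_Y$ be the reduced zero locus of $N_Y^*\to\Omega^1_{M/S}(\log E)$, and let $\sigma$ be induced by $N^*_Y\to\Omega^1_{X/S}$. A conormal vector $v$ at a point $y$ lies in $\Xi_Y$ if and only if
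\begin{equation}\label{eq:v}
v=\xi+\textstyle\sum\lambda_j\,dx_j,\qquad\xi\in T^*_{g(y)}X,
\end{equation}
where the $x_j$ define the divisors $E_j$ through $y$. These $dx_j$ are independent on $Y$. Hence $v$ and $\xi$ determine each other, and the points of $\Xi_Y$ are the $(y,\xi)$ such that $g^*\xi$ is conormal to the stratum through $y$.

\begin{lemma}\label{lem:Xi}
\begin{enumerate}
\item $\Xi_Y$ does not depend on the embedding. A morphism of pairs induces a closed immersion $(\Xi_Y\times_YY_1)_\red\to\Xi_{Y_1}$ that preserves $\xi$.
\item The rule $(y,\xi)\mapsto\xi$ defines a morphism $\kappa$ satisfying {\rm (a), (b), (c)}. Thus $\Xi_Y$ is a cone if $Y$ is projective over $X$.
\item If a closed conical subset of $T^*X_\eta$ lies in a finite union of conormal varieties, the reductions of its integral covectors form a closed subset of dimension at most $n-1$.
\end{enumerate}
\end{lemma}
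\begin{proof}
(1) For a morphism with property (T), pullback of conormal vectors is a closed immersion $N^*_Y\times_YY_1\to N^*_{Y_1}$ that preserves $\xi$. For $h=\mathrm{id}$ it is bijective on the points of the reduced schemes $\Xi$, so it identifies them. Now apply Lemma~\ref{lem:emb}. A morphism of reduced schemes is determined by its effect on points, so the result is independent of all choices.

(2) Choose local \'etale coordinates $z_i$ on $M$ that include the $x_j$. Then $FT^*N$ is the direct sum of $FT^*X$ and the span of the $\omega(z_i)$, and $\kappa(v)$ is the first component of $\omega(v)$. Properties (a) and (b) are clear. Let $v$ be an $\OO_L$-point over $\gamma$. Its image in $\Omega^1_{M/S}\otimes\OO_L$ is $\sum\lambda_jdx_j$, where the $x_j$ vanish identically on $\gamma$. Then $v-\sum\lambda_jdx_j$ lies in $H_1(\mathbb L_{\OO_L/N})$ and equals $\sigma(v)$. So $\sigma(v)$ is integral, and its reduction is $\xi$ by \eqref{eq:v}.

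(3) The conormal variety of $Z\subset X_\eta$ lies in $\sigma(\Xi_{Y,\eta})$ when $Y$ is a regular alteration of the closure of $Z$. So our subset is $\sigma(\K_\eta)$ for a flat cone $\K$. By (b) and (c), the set of reductions is $\kappa(\K_s)$. It is closed, and its dimension is at most $\dim\widehat\K_s\leq n-1$.
\end{proof}

For a closed conical subset $C$, we write $C_Y\subset\Xi_Y$ for the set of $(y,\xi)$ with $\xi\in C$. It is closed by (c). For a regular closed subscheme $W\subset X$ without divisors, $\Xi_W$ is the conormal bundle, and we write $[T^*_WX]$ for its class.

\section{Singular supports of motives}

\subsection{}\label{ss:Phi}
Let $A$ be a motive, or a constructible complex of $\Lambda$-modules, on a scheme $V$. Let $w$ be a function on $V$, with zero scheme $i:W\to V$ and complement $j$. The Kummer class of $w$ gives a morphism $A(-1)[-1]\to j_*j^*A$. Let $\Psi$ be the restriction of its cone to $W$, and let $\Phi_w(A)$ be the fibre of $i^*A\to\Psi$. We obtain a factorization and a distinguished triangle
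\begin{equation}\label{eq:Phi}
i^!A\to\Phi_w(A)\to i^*A,\qquad i^*A\tw{-1}\xrightarrow{\ \cl(w)\ }i^!A\to\Phi_w(A)\xrightarrow{+1},
\end{equation}
where $\cl(w)\in H^2_W(V,\one(1))$ is the class of the divisor. For $\rho:V_1\to V$ there is a morphism $\rho^*\Phi_w(A)\to\Phi_{w\rho}(\rho^*A)$ compatible with \eqref{eq:Phi}. The functor $\Phi$ commutes with smooth pullback and proper pushforward.

\begin{definition}\label{def:ms}
A \emph{test} on $X$ consists of a smooth $X$-scheme $V$, a function $w$ on $V$ and a point $v$ with $w(v)=0$. It \emph{avoids} $C$ if $dw(v)\in T^*_vV$ is not the pullback of a covector in $C$. An object $A$ on $X$ is \emph{micro-supported} on $C$ if, for each test that avoids $C$, the restriction of $\Phi_w(A)$ to the fibre of $W\to S$ through $v$ vanishes near $v$.
\end{definition}

A test that avoids an intersection avoids one of its members. Hence there is a smallest $C$ on which $A$ is micro-supported, denoted by $SS(A)$. Likewise there is a smallest closed conical $\Sigma(A)\subset FT^*X$, containing the zero section, that satisfies the condition for the points of the special fibre. The objects micro-supported on a given $C$ form a thick subcategory.

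For a constructible $\Z_\ell$-complex $\F$, we put $SS(\F)=SS(\F\otimes\mathbb F_\ell)$. By \cite[Theorems~A and~B]{OT}, there is a closed conical subset of $FT^*X$ of dimension at most $n$ such that each morphism from a regular scheme that is transversal to it is $\F\otimes\mathbb F_\ell$-transversal near the special fibre. On $X_\eta$ the same holds for a finite union of conormal varieties, by \cite{Bei} and \cite[Proposition~8.13]{Sai17}. Applied to $W\to X$, this says that $\cl(w)$ in \eqref{eq:Phi} is an isomorphism. With Lemma~\ref{lem:Xi}(3), we get
\begin{equation}\label{eq:dimF}
\dim SS(\F)\leq n .
\end{equation}

\begin{lemma}\label{lem:funct}
Let $f:X\to X'$ be a morphism of smooth $S$-schemes.
\begin{enumerate}
\item If $f$ is smooth, then $\Sigma(f^*A)$ lies in the pullback $f^\circ\Sigma(A)$.
\item If $f$ is proper, then $\Sigma(f_*A)\subset f_\circ\Sigma(A)$ and $SS(f_*A)\subset f_\circ SS(A)$.
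\item If $f$ is a closed immersion, every lift of a non-zero covector of $\Sigma(A)$ lies in $\Sigma(f_*A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), a test on $X$ is a test on $X'$. For (2), a test on $X'$ that avoids $f_\circ C$ pulls back to tests that avoid $C$, and $\Phi$ commutes with $f_*$.

For (3), let $\xi'\notin\Sigma(f_*A)$ restrict to $\xi$. A test on $X$ with $dw(v)=\xi$ extends locally to a test on $X'$. After adding an element of the ideal of $X$ to the function, its differential is $\xi'$. Hence $\Phi_w(A)$ vanishes near $v$. The covectors $\xi$ so obtained form an open conical set, so the non-zero ones lie outside $\Sigma(A)$.
\end{proof}

\subsection{}\label{ss:OT}
We recall \cite[Lemma~1.2 and Proposition~1.3]{OT}. Let $T$ be smooth over $S$ and let $\zeta$ be a generic point of $T_s$. Let $\widetilde T$ be the normalization of $T$ in a Galois covering of $T_\eta$ whose group $G$ is the inertia group at $\zeta$. After shrinking $T$ around $\zeta$, there is a closed conical $\Sigma\subset FT^*T$, containing the line spanned by $\omega(\pi)$, with the following properties.
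\begin{enumerate}
\item The geometric fibre of $\Sigma$ at $\zeta$ is a finite union of lines.
\item Let $W\to T$ be $\Sigma$-transversal, with $W$ regular. Locally around each closed point of $W_s$, the scheme $W$ is smooth over $S$ and has a finite flat covering $T'$, smooth over $S$, such that the normalization $\widetilde T'$ of $T'$ in $\widetilde T_\eta\times_TT'$ is regular and $\widetilde T'_{s,\red}\to T'_s$ is a universal homeomorphism.
\end{enumerate}
If $G$ has an element $\neq1$ of order prime to $p$, then $\widetilde T'_{s,\red}$ is regular. Indeed, the fixed scheme of such an element is regular, and its support is the special fibre.

\begin{proposition}\label{prop:generic}
Let $A$ be a motive on a smooth $S$-scheme $T$. Over a dense open subset of $T_s$, the fibres of $\Sigma(A)$ lie in finite unions of lines.
\end{proposition}
\begin{proof}
We may replace $T$ by an \'etale neighbourhood of a generic point $\zeta$ of $T_s$. Write $j$ for the inclusion of the generic fibre of any scheme. Apply de Jong's theorem \cite[Theorem~6.5]{dJ} over the strict henselization at $\zeta$; it descends from the completion by approximation. By localization and continuity, $A$ then lies in the thick subcategory generated by twists of objects of two kinds.

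The first kind are direct images of dualizable motives on $T_s$. They are micro-supported on the line spanned by $\omega(\pi)$, by smooth purity on the special fibre.

The second kind are the $j_*B$, where $B$ is the direct image of $\one$ under a smooth projective morphism $Y_\eta\to T_\eta$, and $Y$ is as follows. There is a finite covering $T_0\to T$, \'etale over $T_\eta$, with $T_0$ regular and with regular reduced special fibre $\{t_0=0\}$. The scheme $Y$ is projective over $T_0$ and locally smooth over $T_0[x_1,\dots,x_r]/(x_1\cdots x_r-t_0)$.

Choose a Galois covering $\widetilde T$ that dominates $T_0$ and whose group has an element $\neq1$ of order prime to $p$. Let $\Sigma$ be as in \S\ref{ss:OT}. For a test that avoids $\Sigma$, the morphism $h:W\to T$ is $\Sigma$-transversal near $v$, and $W$ is smooth over $S$ there. As $B$ is dualizable, purity identifies $\cl(w)$ with a twist of the base change morphism $h^*j_*B\to j_*h^*B$. We must show that this is an isomorphism.

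Call $q:Z\to Y$ \emph{good} if $q^*j_*\one\to j_*\one$ is an isomorphism. By proper base change it suffices to show that $Y\times_TW\to Y$ is good. Let $\rho:Z'\to Z$ be finite, and suppose that $\one\to\rho_*\one$ has a retraction. If $q\rho$ is good, so is $q$, because its base change morphism is a retract of $\rho_*$ applied to that of $q\rho$. With rational coefficients, a retraction exists when $\rho$ is surjective and either $\rho$ is flat or $Z$ is geometrically unibranch \cite[\S3.3]{CD19}. Its existence is preserved by base change.

We apply this three times. First, $T'\to W$ is finite and flat. Next, $\widetilde T'\to T_0\times_TT'$ is finite and surjective. Its target is geometrically unibranch, since its generic fibre is normal and $\widetilde T'_s\to T'_s$ is radicial. So it suffices to show that $Y\times_{T_0}\widetilde T'\to Y$ is good.

Locally on $\widetilde T'$ we have $t_0=ut^e$, where $u$ is a unit and $t$ defines the regular divisor $\widetilde T'_{s,\red}$. Thus $Y\times_{T_0}\widetilde T'$ is locally smooth over the normal scheme $\{x_1\cdots x_r=ut^e\}$. This has the finite covering $\{y_1\cdots y_r=t\}$, given by $x_1=uy_1^e$ and $x_i=y_i^e$ for $i>1$. The covering is regular, and its reduced special fibre has normal crossings.

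By absolute purity, $j_*\one$ on the covering is the tensor product of the cones of the Gysin morphisms of the divisors $y_i=0$. On $Y$ the same holds with the divisors $x_i=0$. Pullback multiplies each Gysin morphism by $e$, which is invertible. So the covering is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hol}]
On $X_\eta$, the motive $\M$ is generated by twists of direct images of $\one$ under projective morphisms from smooth varieties. The argument of Lemma~\ref{lem:funct}(2) and generic smoothness show that it is micro-supported on a finite union of conormal varieties. By Lemma~\ref{lem:Xi}(3), it remains to prove $\dim\Sigma(\M)\leq n$.

Embed $X$ in $P=\PP^N_S$ by an immersion followed by the cubic Veronese embedding, and let $A$ be the extension of $\M$ by zero. Let $Q\subset P\times_SP^\vee$ be the universal hyperplane, with projections $\mathsf p$ and $\mathsf p^\vee$ and local equation $q$. Put $R=\mathsf p^\vee_*\mathsf p^*A$. The fibres of $Q\times_{P^\vee}Q\to P\times_SP$ are $\PP^{N-1}$ over the diagonal and $\PP^{N-2}$ elsewhere. By the projective bundle formula, $A\tw{1-N}$ is therefore the cone of a morphism to $\mathsf p_*\mathsf p^{\vee*}R$ from an object pulled back from $S$.

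Let $\xi\in\Sigma(A)$ be a covector at $x$ that is not a multiple of $d\pi$. By Lemma~\ref{lem:funct}, there are a hyperplane $H\ni x$ and a covector $\theta\in\Sigma(R)$ at $H$ with $\xi-\theta=\lambda\,dq$. Here $\lambda\neq0$. So $H=H(\xi)$ is the hyperplane through $x$ whose conormal line is spanned by the image of $\xi$ in $T^*_xP_s$. Symmetrically, the line $[\theta]$ determines $x$, and hence $[\xi]$. Proposition~\ref{prop:generic} applied to $R$ now gives:
\begin{equation}\label{eq:finite}
\text{for general }H\in P^\vee_s,\text{ only finitely many }[\xi]\in\PP(\Sigma(A))\text{ have }H(\xi)=H .
\end{equation}

Suppose that $\Sigma(\M)$ has a component $\Gamma$ of dimension at least $n+1$. Its inverse image $\Gamma'$ in $FT^*P|_{X_s}$ is irreducible, lies in $\Sigma(A)$ by Lemma~\ref{lem:funct}(3), and satisfies $\dim\PP(\Gamma')\geq N+1$. To contradict \eqref{eq:finite}, it suffices to show that $\xi\mapsto H(\xi)$ is dominant on $\Gamma'$.

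The closure of the image of $\Gamma$ in $T^*X_s$ has dimension at least $d+1$. Choose in it an irreducible closed cone $\Gamma_0$ of dimension $d+1$. Let $I$ be the variety of pairs $(x,H)$ such that $x\in X_s\cap H$ and the differential at $x$ of the equation of $H$ lies in $\Gamma_0$. It is irreducible of dimension $N$.

Fix $(x,\xi)\in\Gamma_0$, and consider the cubics that vanish at $x$ with differential $\xi$. Their $1$-jets at any other point are arbitrary. Since $\Gamma_0$ has dimension $d+1$, which is the dimension of the space of $1$-jets at a point, a general such cubic $H$ has $(y,H)\in I$ for only finitely many $y$. So $I\to P^\vee_s$ has a finite non-empty fibre and is dominant. This proves the claim.
\end{proof}

\section{Characteristic cycles of $\ell$-adic complexes}

\subsection{}\label{ss:loc}
In the situation of \S\ref{ss:Phi}, let $T\subset W$ be closed, and let $\K\subset T$ be a closed subset outside which $\Phi_w(A)|_T$ vanishes. From \eqref{eq:Phi} we get
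\begin{equation}
\loc:H^i_W(V,A)\to H^i(T,\Phi_w(A))=H^i_\K(T,\Phi_w(A))\to H^i_\K(T,A).
\end{equation}
This map is natural in $A$, compatible with pullback, and zero on classes of the form $a\cup\cl(w)$. If a class has support in a closed set $Z$ with $Z\cap T\subset\K$, its image under $\loc$ is simply its restriction.

Now let $Y\to N$ be a closed immersion of regular quasi-projective schemes, with ideal $I$, and let $A$ be an object on $N$. A morphism $\mathcal V\to I$ from a vector bundle defines a function $w$ on the total space $V$ of $\mathcal V$. This function vanishes on $V_Y=V|_Y$, and its differential there is given by the induced map $V_Y\to N^*_Y$. A closed cone $\K\subset N^*_Y$ is \emph{admissible} if, for every $\mathcal V\to I$, the object $\Phi_w(A)|_{V_Y}$ is supported on the inverse image of $\K$.

When $\mathcal V\to I$ is surjective, $V_Y\to N^*_Y$ is an affine space bundle. So $\loc$ descends to
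\begin{equation}
\mu:H^i_Y(N,A)\to H^i_\K(N^*_Y,A|_Y).
\end{equation}
For an arbitrary $\mathcal V\to I$, the map $\loc$ is the pullback of $\mu$. To see this, restrict from the direct sum of the two bundles. In particular $\mu$ does not depend on the surjection.

\begin{lemma}\label{lem:mu}
Let $a\in H^i_Y(N,A)$.
\begin{enumerate}
\item Let $Y_1\subset N_1$ be another such immersion, $\rho:N_1\to N$ a morphism with $\rho(Y_1)\subset Y$, and $\theta:\rho^*A\to A_1$ a morphism. Suppose that $a_1\in H^i_{Y_1}(N_1,A_1)$ maps to $\theta\rho^*a$ in $H^i_{\rho^{-1}Y}(N_1,A_1)$. Then $\theta\mu(a)$ and $\mu(a_1)$ have the same pullback to $N^*_Y\times_YY_1$, with support in the union of the inverse images of the two admissible cones.
\item Let $f$ be a section of a vector bundle $\mathcal E$ of rank $r$ on $N$, whose zero scheme $Y_1$ in $Y$ is regular of codimension $r$. Let $\iota:N^*_Y|_{Y_1}\to N^*_{Y_1}$ be the inclusion. Then
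\begin{equation}
\mu(a\cup\cl(f))=(-1)^r\iota_*\bigl(\mu(a)|_{Y_1}\bigr),
\end{equation}
with support in any admissible cone for $Y_1$ that contains $\K|_{Y_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Pull back a surjection $\mathcal V\to I$ by $\rho$, and use the compatibility of $\loc$ with pullback.

(2) On $V_1=V\times_N\mathcal E^\vee$, consider the function $w_1=w+\tw{\zeta,f}$, where $\zeta$ is the tautological section. It computes $\mu$ for $Y_1$. We claim that
\begin{equation}\label{eq:recip}
\loc(a\cup\cl(f))=(-1)^r\loc(a\cup\cl(\zeta)).
\end{equation}
By the splitting principle we may assume that $\mathcal E$ is a sum of line bundles, so that $f=(f_i)$ and $\zeta=(\zeta_i)$. The class $a_i=a\cup\prod_{j<i}\cl(\zeta_j)\cup\prod_{j>i}\cl(f_j)$ has support in a closed subscheme on which $w_1=\zeta_if_i$. Hence $a_i\cup\cl(f_i)+a_i\cup\cl(\zeta_i)=a_i\cup\cl(w_1)$, and $\loc$ kills this class. Taking $i=1,\dots,r$ gives \eqref{eq:recip}.

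Let $z:V\to V_1$ be the zero section. The class $a\cup\cl(\zeta)$ is the image of $a$ under the Gysin morphism $z_*A\to A\tw r$, and $\Phi_{w_1}(z_*A)=z_*\Phi_w(A)$. By naturality in $A$, its localization is $z_*\loc(a)$.
\end{proof}

\subsection{}
A constructible complex of $\Lambda$-modules on a pair, or on an ambient scheme $(M,E)$, is \emph{unipotent} if its cohomology sheaves are successive extensions of constant sheaves on each connected component of each open stratum. Unipotent complexes form the triangulated category generated by the constant sheaves $\mathbb F_\ell$ on the components of the closed strata. They are stable under pullback by morphisms of pairs.

\begin{lemma}\label{lem:lift}
Let $Y\to M$ be an embedding with $M$ affine. Let $M'$ run through the affine \'etale neighbourhoods of $Y$ in $M$. Restriction to $Y$ is an equivalence from the colimit of the categories of unipotent complexes on the $M'$ to the category of unipotent complexes on $Y$.
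\end{lemma}
\begin{proof}
For two generators, $\HH$ is a constant complex on the intersection of the two strata, by purity. It restricts to the corresponding $\HH$ on $Y$, by absolute purity. For a torsion complex $B$ that is bounded below, $\varinjlim R\Gamma(M',B)=R\Gamma(Y,B)$ by Gabber's affine base change theorem \cite{Gab}. So the functor is fully faithful. Idempotents lift to the henselization, so all generators are in its image.
\end{proof}

\subsection{}\label{ss:gamma}
Let $\F$ be a constructible $\Z_\ell$-complex on $X$, and let $C\supset SS(\F)$. We carry out the constructions modulo each $\ell^\nu$, keeping the same letters, and then pass to the limit. A pair $g:Y\to X$ is \emph{adapted} to $\F$ if $g^*\F^\vee$ is unipotent modulo $\ell$, and hence modulo each $\ell^\nu$.

Every integral quasi-projective $X$-scheme has an adapted alteration of degree prime to $\ell$. To construct it, take a finite Galois covering of its normalization on which the cohomology sheaves of $\F^\vee$ modulo $\ell$ are constant along some stratification, and divide by an $\ell$-Sylow subgroup. The monodromy groups are then $\ell$-groups, hence unipotent. Blow up so that the closures of the strata become divisors, and apply Gabber's theorem. The same works for finitely many complexes at once.

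Let $Y$ be adapted and affine. A \emph{chart} consists of an embedding in an affine $M$, a unipotent complex $U$ on $M$, and an isomorphism $U|_Y\simeq g^*\F^\vee$. Charts exist by Jouanolou's trick and Lemma~\ref{lem:lift}. Let $c$ be the codimension of $Y$ in $N=X\times_SM$, and put $A=\F\boxtimes U$. We need two facts, which can be checked when $U$ is a constant sheaf on a closed stratum $E_J$.

First, the natural morphism $A\to\HH(\pr_X^*\F^\vee,\pr_M^*U)$ is an isomorphism. This follows from biduality on $X$ and the smoothness of $X\times_SE_J\to X$. Consequently the isomorphism $g^*\F^\vee\simeq U|_Y$, followed by cup product with the class of $Y$ in $N$, defines an element
\begin{equation}
\mathrm{id}_Y\in H^{0}_Y(N,A\tw c).
\end{equation}

Second, $C_Y$ is admissible for $A$. Indeed, the restriction of $(V,w)$ to $X\times_SE_J$ gives tests on $X$. If such a test does not avoid $C$ at a point above $v\in N_Y^*$, then $v$ has the form \eqref{eq:v} with $\xi\in C$.

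Put $\mathcal E=\F\otimes\F^\vee$, and let $q:C_Y\to Y$ be the projection. We define
\begin{equation}
\gamma_Y=(-1)^c\mu(\mathrm{id}_Y)\in H^0_{C_Y}(N^*_Y,g^*\mathcal E\tw c)=H^0(C_Y,q^!g^*\mathcal E).
\end{equation}
The last group does not involve the chart. For a morphism of pairs $h:Y_1\to Y$, base change to $C_Y\times_YY_1$ followed by pushforward to $C_{Y_1}$ defines a map $h^*$ between these groups.

\begin{proposition}\label{prop:gamma}
The class $\gamma_Y$ is independent of the chart. It extends uniquely to all adapted pairs in such a way that $h^*\gamma_Y=\gamma_{Y_1}$ for every morphism $h:Y_1\to Y$.
\end{proposition}
\begin{proof}
First let $Y$ and $Y_1$ be affine, with arbitrary charts. We prove $h^*\gamma_Y=\gamma_{Y_1}$; the case $h=\mathrm{id}$ gives the independence. There are two basic cases.

(a) The chart of $Y_1$ maps to that of $Y$ by a morphism with property (T), $U_1$ is the pullback of $U$, and $Y_1$ is the full inverse image of $Y$. Then $\mathrm{id}_{Y_1}$ and $N^*_{Y_1}$ are the pullbacks of $\mathrm{id}_Y$ and $N^*_Y$. Lemma~\ref{lem:mu}(1) applies. In particular, we may always replace $M$ by an \'etale neighbourhood.

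(b) The two pairs have the same $(M,U)$, and $Y_1\subset Y$. On an affine \'etale neighbourhood of $Y_1$ in $M$, the normal bundle of $Y_1$ in $Y$ extends to a vector bundle, which has a section $f$ cutting out $Y_1$ in $Y$. Then $\mathrm{id}_{Y_1}=\mathrm{id}_Y\cup\cl(f)$. Lemma~\ref{lem:mu}(2) applies, and its sign is absorbed by the factor $(-1)^c$.

In general, take $M_2$ as in Lemma~\ref{lem:emb}. The pullbacks of $U$ and $U_1$ to $M_2$ are unipotent extensions of the same complex on $Y_1$. By Lemma~\ref{lem:lift} they are isomorphic on an \'etale neighbourhood, so they define the same class. Each of the morphisms $M_2\to M$ and $M_2\to M_1$ gives a step (a), to the inverse image of $Y$ or $Y_1$, followed by a step (b). So this class equals both $h^*\gamma_Y$ and $\gamma_{Y_1}$.

An arbitrary $Y$ has a vector bundle torsor $Y'\to Y$ with $Y'$ affine. The map $h^*$ for this torsor is bijective, so $\gamma_{Y'}$ descends to $Y$. Fibre products of such torsors show that the result is well defined and compatible with all morphisms.
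\end{proof}

The classes $\gamma_Y$ are compatible as $\nu$ varies: $U$ has finite Tor-dimension near $Y$, and its reduction is again a chart.

\subsection{}
Let $Y$ be adapted and projective over $X$, and let $b:g^*\mathcal E\to g^!\Z_\ell$ be a morphism. Applying $b$ to $\gamma_Y$ gives an element of $H_{2n}(C_Y)$, and hence a class
\begin{equation}
B_Y(b)\in H_{2n}(C).
\end{equation}
By adjunction, $b$ also gives $g_*b\in\Hom(\mathcal E,\Z_\ell)=\operatorname{End}(\F)$. For a morphism $h:Y_1\to Y$ of such pairs, Proposition~\ref{prop:gamma} and the projection formula show that
\begin{equation}\label{eq:Bh}
B_{Y_1}(b_1)=B_Y(h_*b_1).
\end{equation}
Indeed, both sides are images of one class on $C_Y\times_YY_1$.

\begin{proposition}\label{prop:trace}
There is a unique linear map $\tr:\operatorname{End}(\F)\to H_{2n}(C)$ such that $\tr(g_*b)=(-1)^nB_Y(b)$ for all $Y$ and $b$.
\end{proposition}
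\begin{proof}
We may assume that $X$ is connected. Fix an adapted alteration $g_0:Y_0\to X$ of degree $\delta$ prime to $\ell$. As $g_0^!\Z_\ell=\Z_\ell$, each $u\in\operatorname{End}(\F)$ gives a morphism $g_0^*u:g_0^*\mathcal E\to g_0^!\Z_\ell$, and $g_{0*}g_0^*u=\delta u$. So it suffices to prove $\delta B_Y(b)=B_{Y_0}(g_0^*g_*b)$.

Let $y=\dim Y$, so that $g^!\Z_\ell=\Z_\ell\tw{y-n}$. The refined pullback $g_0^![Y]$ lies in $\CH_y(Y\times_XY_0)$. By Gabber's theorem it is the image of a sum $\sum n_i[Y_i]$ with $n_i\in\Z_{(\ell)}$, where the $Y_i$ are pairs of dimension $y$ with projective morphisms of pairs $h_i:Y_i\to Y$ and $h_i':Y_i\to Y_0$. Put $b_i=h_i^*b$.

The image of $g_0^![Y]$ in $\CH_y(Y)$ is $\delta[Y]$, so $\sum n_ih_{i*}b_i=\delta b$. The base change to $Y_0$ of the trace morphism of $g$ is given by the cycle class of $g_0^![Y]$, so $\sum n_ih'_{i*}b_i=g_0^*g_*b$. We conclude by \eqref{eq:Bh}.
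\end{proof}

\begin{definition}\label{def:CC}
We put $CC(\F)=\tr(\mathrm{id}_\F)\in H_{2n}(SS(\F))$. By \eqref{eq:dimF} we may apply $\cyc$ to this class. The resulting $n$-cycle, with coefficients in $\Z_\ell$, is also denoted by $CC(\F)$.
\end{definition}

\begin{proposition}\label{prop:props}
\begin{enumerate}
\item For $u:\F\to\F'$ and $u':\F'\to\F$ we have $\tr(u'u)=\tr(uu')$.
\item The cycle $CC(\F)$ is additive in distinguished triangles, depends only on $\F\otimes\Q$, and commutes with \'etale pullback.
\item For a regular integral closed subscheme $W\subset X$, we have $CC(\Z_{\ell,W})=(-1)^{\dim W}[T^*_WX]$.
\item For $f:X\to X'$ projective, $CC(f_*\F)=f_!CC(\F)$ in $H_{2n'}(f_\circ SS(\F))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Throughout, $Y$ is adapted to all the complexes involved, and we compute on an affine torsor over $Y$.

(1) Extend $u^\vee$ to a morphism $U'\to U$ by Lemma~\ref{lem:lift}. The two classes $\mathrm{id}_Y$ have the same image in $H^0_Y(N,\F'\boxtimes U\tw c)$. Apply $\mu$, and then the morphism $g^*(\F'\otimes\F^\vee)\to\Z_\ell$ given by $u'$ on an alteration.

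(2) Given a triangle $\F'\to\F\to\F''$, extend its dual to a triangle $U''\to U\to U'$. Let $A^0$ be the fibre of $\F\boxtimes U\to\F''\boxtimes U'$. It is the complex of filtered homomorphisms from $\pr_X^*\F^\vee$ to $\pr_M^*U$, and it maps to $A$, $A'$ and $A''$. The filtered isomorphism $g^*\F^\vee\simeq U|_Y$ defines a class with coefficients in $A^0$ that maps to the three classes $\mathrm{id}_Y$. On $A^0|_Y$, the evaluation for $\F$ is the sum of the evaluations for $\F'$ and $\F''$, as in \cite[Exp.~III, 4.13]{SGA5}. Naturality of $\mu$ gives additivity.

If $\F$ is torsion, a multiple of $\mathrm{id}_\F$ is zero, so its cycle vanishes. Finally, an \'etale morphism $X_1\to X$ induces an \'etale morphism $X_1\times_SM\to X\times_SM$. So the last assertion follows from Proposition~\ref{prop:gamma}.

(3) Take $Y=W$, with $U$ constant and $b$ the evaluation, so that $g_*b=\mathrm{id}$. The assertion is local. We may thus assume that $W$ is cut out in $W\times_SM$ by $m$ functions $f$, where $m$ is the relative dimension of $M$. The complex $A$ is constant on $W\times_SM$ and zero elsewhere, and $\mathrm{id}_Y=1\cup\cl(f)$. Lemma~\ref{lem:mu}(2) gives $\mu(\mathrm{id}_Y)=(-1)^m[T_W^*X]$. Since $c=n+m-\dim W$, the total sign is $(-1)^{\dim W}$.

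(4) Put $\G=f_*\F$ and $\rho=f\times\mathrm{id}:N\to N'=X'\times_SM$. Take for $Y$ an alteration of $X$ of degree $\delta$, and let $b=g^*\mathrm{id}_\F$. We mark with a prime the objects attached to $\G$ and to $g'=fg$. Then $c=c'+n-n'$.

By duality, $\G^\vee=f_*\F^\vee\tw{n-n'}$. The counit gives $u:f^*\G^\vee\to\F^\vee\tw{n-n'}$, which we extend to $U'\to U\tw{n-n'}$. The pushforward of $\mathrm{id}_Y$ to $N'$ and the image of $\mathrm{id}'_Y$ under this extension are both classes with coefficients in $\G\boxtimes U$. They are equal, because under duality for $\rho$ both correspond to $g^*u$ followed by the class of $Y$. So Lemma~\ref{lem:mu}(1) applies to the counit $\rho^*(\G\boxtimes U)\to\F\boxtimes U$.

The map between the two conormal bundles of $Y$ is the base change of $df$ along $\sigma$, since both bundles are extensions with subbundle the conormal bundle of $Y$ in $M$. Moreover $n+c\equiv n'+c'$ modulo $2$. Hence
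\begin{equation}
(-1)^{n'}B'_Y(b')=(-1)^nf_!B_Y(b),
\end{equation}
where $b'$ is the composite of $b$ with the counit $f^*\G\to\F$ and with $u$. Now $g'_*b'=\delta\cdot\mathrm{id}_\G$, and Proposition~\ref{prop:trace} concludes the proof.
\end{proof}

\section{The Riemann--Roch theorem and the conductor formula}

\subsection{}
We first show that the cycle of a motive is algebraic, and prove the pushforward formula in Chow groups. We then identify the cycle on $S$ and on the generic fibre.

\begin{proposition}\label{prop:alg}
Let $\M$ be a pure motive on $X$. There is a unique class $CC(\M)\in\CH_n(SS(\M))$ whose cycle is $CC(\F)$, for a given $\ell$ and any lattice $\F$ in $\M_\ell$. It is independent of $\ell$. For $f:X\to X'$ projective,
\begin{equation}
CC(f_*\M)=f_!CC(\M)\quad\text{in }\CH_{n'}(f_\circ SS(\M)).
\end{equation}
\end{proposition}
\begin{proof}
Put $C=SS(\M)$. By Theorem~\ref{thm:hol}, $\CH_n(C)$ is a group of cycles, which gives uniqueness.

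By purity, $\mathrm{id}_\M$ is a finite sum of composites $\M\to g_*\one\tw i\to\M$, with $Y$ regular and projective over $X$. Since $g_*\one$ is a direct summand of the corresponding object for any regular alteration of $Y$, we may assume that each $Y$ is a pair adapted to $\F$ and $f_*\F$. We may also assume this for two given primes at once. Consider one term, and write its two morphisms as
\begin{equation}
\alpha:g^*\M\to\one\tw i,\qquad\beta:\one\tw i\to g^!\M .
\end{equation}
Choose an embedding $Y\to M$, with $M$ of relative dimension $m$. Then $\beta$ is an element of $H^0_Y(N,\pr_X^*\M\tw{m-i})$. As in \S\ref{ss:gamma}, the cone $C_Y$ is admissible for $\pr_X^*\M$. The construction of \S\ref{ss:loc} for motives therefore gives
\begin{equation}\label{eq:alg}
(-1)^{n+c}\,\alpha\bigl(\mu(\beta)\bigr)\in H^{2m}_{C_Y}(N^*_Y,\Q(m))=\CH_n(C_Y)_\Q .
\end{equation}
Let $CC(\M)$ be the sum of the images of these classes in $\CH_n(C)$.

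We compare it with $CC(\F)$, enlarging $C$ by $SS(\F)$. After multiplication by an integer, $\alpha$ and $\beta$ are realized by morphisms of $\Z_\ell$-complexes. By biduality, $\beta$ corresponds to a morphism $\beta^\vee:g^*\F^\vee\to g^!\Z_\ell\tw{-i}$, whose target is constant. Pass to an affine torsor over $M$, and then to a chart. By Lemma~\ref{lem:lift}, $\beta^\vee$ extends to a morphism from $U$ to a constant complex, and this extension sends $\mathrm{id}_Y$ to $\beta$.

Realization commutes with $\Phi$, and $\mu$ is natural. So the homology class of \eqref{eq:alg} is $(-1)^nB_Y(\alpha\otimes\beta^\vee)$. The endomorphism $g_*(\alpha\otimes\beta^\vee)$ is the chosen term of $\mathrm{id}_\F$. Summing over the terms and using Proposition~\ref{prop:trace}, we find that the cycle of $CC(\M)$ is $CC(\F)$. As the same class serves for two primes, it is independent of $\ell$.

Applying $f_*$ to the factorizations of $\mathrm{id}_\M$ shows that $f_*\M$ is pure, with the same $Y$ and $M$. The new $\beta'$ is the pushforward of $\beta$ under $\rho:X\times_SM\to X'\times_SM$. The new $\alpha'$ is the composite of $\alpha$ with the counit $f^*f_*\M\to\M$. Apply Lemma~\ref{lem:mu}(1), for motives, to this counit. As in Proposition~\ref{prop:props}(4), the class \eqref{eq:alg} for $f_*\M$ is the Gysin pullback along $df$ of the class for $\M$. By Lemma~\ref{lem:funct}(2), this equality takes place on a cone supported on $f_\circ SS(\M)$.
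\end{proof}

\begin{proposition}\label{prop:dimone}
Let $\G$ be a $\Z_\ell$-complex on $S$ with quasi-unipotent monodromy. The coefficient of $[T^*_sS]$ in $CC(\G)$ is $-a(\G)$.
\end{proposition}
\begin{proof}
For an endomorphism $u$ of a complex on $S$, let $\lambda(u)$ be the coefficient of $[T^*_sS]$ in $\tr(u)$. The assertion holds for $\Z_{\ell,s}$ and $\Z_{\ell,S}$, by Proposition~\ref{prop:props}(3). By additivity, it remains to treat the direct summands of $g_*\Q_\ell$, where $g:Y=\Spec\OO_L\to S$ and $L/K$ is Galois with group $G\neq1$. By Proposition~\ref{prop:props}(1), it suffices to show that $\lambda$, on the endomorphisms $\theta\in G$ of $\F=g_*\Z_\ell$, is minus the Artin character.

Let $\pi_L$ be a uniformizer of $L$, and put $i_G(\theta)=\operatorname{ord}_L(\theta\pi_L-\pi_L)$. The endomorphism $\sum_\theta\theta$ factors through $\Z_{\ell,S}$, so $\sum_\theta\lambda(\theta)=0$. It is therefore enough to prove $\lambda(\theta)=i_G(\theta)$ for $\theta\neq1$.

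Make $Y$ a pair by its closed point, and embed it by $\pi_L$ in $M=\mathbb A^1_S$, with the origin as divisor. Then $N=M$ and $c=1$. The ideal of $Y$ is generated by an Eisenstein polynomial $P$, and we take $w=\zeta P$ on $M\times\mathbb A^1_\zeta$. The cone $C_Y$ is the union of the zero section and the closed fibre of $N_Y^*$. Since $P$ is Eisenstein, this closed fibre represents $[T^*_sS]$.

Identify $\F^\vee$ with $\F$ by the trace form, and let $\varepsilon:g^*\F\to\Z_\ell$ be the counit. Then $b=\varepsilon\theta\otimes\varepsilon$ satisfies $g_*b=\theta$. Extend the second factor $\varepsilon$ to a morphism from $U$ to the constant sheaf. It sends $\mathrm{id}_Y$ to an element of
\begin{equation}
H^2_Y(M,\pr^*\F(1))=H^2_{Y\times_SY}(Y\times_SM,\Z_\ell(1)).
\end{equation}
Here $Y\times_SY$ is the union of the graphs $\Gamma_\theta$ of the elements of $G$, and our element is the class of the diagonal $\Gamma_1$.

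The functor $\Phi$ commutes with the finite morphism $Y\times_SM\to M$, and applying $\varepsilon\theta$ amounts to restricting to $\Gamma_\theta$. So $\tr(\theta)$ is the localization of $\cl(\Gamma_1)$ on $\Gamma_\theta\times\mathbb A^1_\zeta$, the sign $(-1)^{n+c}$ being $1$. For $\theta\neq1$, the two graphs meet only at the closed point. By \S\ref{ss:loc}, the localization is then the ordinary restriction. This is $i_G(\theta)$ times the closed fibre.
\end{proof}

\begin{proposition}\label{prop:hor}
Let $\F$ be a lattice in the realization of a motive. The horizontal part of $CC(\F)$ is $-CC(\F|_{X_\eta})$.
\end{proposition}
\begin{proof}
We follow the comparison argument of \cite{SXY}. Section~4 and Proposition~\ref{prop:dimone} hold, with the same proofs, when $S$ is replaced by $\Spec\bar K$ or by the henselization of a smooth curve over $\bar K$. In these cases $T^*X$ is the usual cotangent bundle, $(y,\xi)\mapsto\xi$ is a morphism on all of $\Xi_Y$, and $\cyc$ is the pushforward along it.

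Write $CC^\flat$ for the cycle obtained over $\bar K$. A chart over $S$ induces a chart over $\bar K$, and the dimension drops by one. So the horizontal part of $CC(\F)$ becomes $-CC^\flat(\F)$ over $\bar K$. We must show $CC^\flat=CC$ on realizations of motives.

On a curve, a chart over $\bar K$ induces a chart over the henselization at a closed point $y$. Realizations of motives have quasi-unipotent local monodromy. So Proposition~\ref{prop:dimone} shows that the multiplicity in $CC^\flat$ of the fibre at $y$ is $-a_y$.

In general, both cycles commute with open restriction and with closed immersions, so we may work on a projective space. Let $\Gamma$ be a component of the singular support. After a Veronese embedding, the components have distinct dual hypersurfaces, because we are in characteristic zero. A general pencil has its axis transversal to the singular support, and gives a morphism $f$ from the blow-up of the axis to $\PP^1$. At a point $y$ where the pencil meets the dual of $\Gamma$, the fibre contains a single characteristic point. It lies on $\Gamma$ only, with intersection multiplicity one.

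By Proposition~\ref{prop:props}(2) and (4) and the case of curves, the multiplicity of $\Gamma$ in $CC^\flat(\F)$ is $-a_y(f_*\F)$. By the Milnor formula \cite[Theorem~5.9]{Sai17}, this is also its multiplicity in $CC(\F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $\ell\neq p$, Proposition~\ref{prop:props}(2) shows that $\M\mapsto CC(\F)$ is a homomorphism on $K_0(\DM(X))$, with values in the cycles with coefficients in $\Z_\ell$. On pure motives, which generate the group, its values are rational and independent of $\ell$ by Proposition~\ref{prop:alg}. So the same holds for all motives. The multiplicities then lie in $\Q\cap\Z_\ell$ for every $\ell\neq p$, and hence in $\Z[1/p]$.

Part (1) follows from Definition~\ref{def:CC} and Proposition~\ref{prop:props}(2). Part (2) is Proposition~\ref{prop:hor} together with Proposition~\ref{prop:props}(3). Formula \eqref{eq:main} is the signed sum of the formulas of Proposition~\ref{prop:alg} for the $\M_j$. If $\dim f_\circ SS(\F)\leq n'$, we apply $\cyc$ to Proposition~\ref{prop:props}(4) and obtain an equality of cycles.

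For (4), we have $([T^*_sS],d\pi)=1$ and $([T^*_SS],d\pi)=0$. The complex $f_*\M_\ell$ has quasi-unipotent monodromy. So \eqref{eq:main}, \eqref{eq:dpi} and Proposition~\ref{prop:dimone} give
\begin{equation}
\deg\,(CC(\M),d\pi)=(CC(f_*\M),d\pi)=-a(f_*\M_\ell).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first two assertions follow from \eqref{eq:main}, \eqref{eq:dpi} and Theorem~\ref{thm:main}(4). For the last one, factor $g$ through a closed immersion in a projective space over $X$. This reduces us to the case where $Y$ is a closed subscheme of $X$, and then $CC(\one_Y)=(-1)^y[T^*_YX]$.

The sheaf $\Omega^1_{Y/S}$ is resolved by $\mathcal N^\vee_{Y/X}\to\Omega^1_{X/S}|_Y$. By \S\ref{ss:chow}, $([T^*_YX],d\pi)$ is the image of the localized top Chern class of the induced section of $\Omega^1_{X/S}\otimes\OO(1)$ on the projective conormal bundle. This image is the localized Chern class $c^Y_{y,Y_s}(\Omega^1_{Y/S})\cap[Y]$; see \cite[\S1]{Blo} and \cite[\S14.4]{Ful}.
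\end{proof}

\end{document}
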